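# Finiteness theorems for the cohomology of Hamiltonian and divergence free vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact manifold with a volume form or a symplectic form $\omega$. We prove that the continuous cohomology of the Lie algebra of vector fields preserving $\omega$ is finite-dimensional in every degree, for trivial and for tensor coefficients. This is the analog of the finiteness theorem of Gelfand and Fuks for the Lie algebra of all vector fields. It rests on the corresponding statement for formal Hamiltonian and divergence free vector fields, which we derive from the theory of holonomic modules. We also show that the total cohomology of these formal Lie algebras is infinite-dimensional, which answers a question going back to Gelfand, Kalinin and Fuks.

## Introduction

This paper settles the two basic finiteness questions for the cohomology of the Lie algebras of volume preserving and of symplectic transformations: whether each cohomology space is finite-dimensional, and whether their sum is.

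In [Ne04], Neeb compares the locally smooth cohomology $H^q_s(G,\mathfrak a)$ of an infinite-dimensional Lie group with the continuous cohomology $H^q_c(\mathfrak g,\mathfrak a)$ of its Lie algebra. He reduces the classification of abelian extensions of $G$ to $H^2_c(\mathfrak g,\mathfrak a)$ and to the topology of $G$. For the circle, the required Lie algebra cohomology is known, and this gives complete results ([Ne04, Sect. X]). For the Lie algebra $\mathcal V(M,\omega)$ of vector fields preserving a volume form, Section XI of that paper constructs a map $H^q_{\rm dR}(M)\to H^q_c(\mathcal V(M,\omega),\mathbb R)$ in each degree. We ask how large the target can be.

For the Lie algebra of all vector fields on a compact manifold, Gelfand and Fuks proved that each cohomology space is finite-dimensional [GF69]. For the Lie algebra $W_n$ of formal vector fields, even the total cohomology is finite-dimensional [GF70]. Both results depend on the Euler field, which makes all cochains of non-zero weight acyclic. The Euler field preserves neither a volume form nor a symplectic form, and Gelfand, Kalinin and Fuks found a class of positive weight for the formal Hamiltonian fields in the plane [GKF72]. Perchik's computations of Euler characteristics [Pe76] produced many more and suggested that the total cohomology is infinite-dimensional (see also [Fu86, Ch. 2] and [KoM09]).

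In the other direction, the formal cohomology is known in a stable range of degrees [GS73], and for the plane there are results and conjectures in [MF14]. On compact manifolds, the second cohomology with trivial coefficients was determined by Janssens and Vizman in the symplectic case [JV16], and by Janssens, Ryvkin and Vizman for exact divergence free fields [JRV24]. Gelfand's conjecture [Ge70], that graded subalgebras of finite codimension in $W_n$ have finite-dimensional cohomology in each degree, was proved by Feigin, Kanel-Belov and Khoroshkin [FKK22]. The Lie algebras considered here have infinite codimension in $W_n$. To our knowledge, both finiteness questions have remained open for them, even in the plane.

Let $\widehat{\mathfrak p}$ be the Lie algebra of formal divergence free, or formal Hamiltonian, vector fields on $\mathbb R^n$, $n\ge2$. We prove the following.

**(A)** *For every closed subalgebra $\widehat{\mathfrak h}\subseteq\widehat{\mathfrak p}$ of finite codimension and every finite-dimensional continuous module $F$, all spaces $H^q_c(\widehat{\mathfrak h},F)$ are finite-dimensional* (Theorem II.3).

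**(B)** *Let $\omega$ be a volume form or a symplectic form on a compact manifold $M$, and let $\mathfrak a$ be $\mathbb R$ or the space of smooth sections of a tensor bundle. Then all spaces $H^q_c(\mathcal V(M,\omega),\mathfrak a)$ are finite-dimensional* (Theorems IV.4 and V.2).

**(C)** *The total cohomology $H^*_c(\widehat{\mathfrak p},\mathbb R)$ is infinite-dimensional. There is a $\kappa>0$ such that, for infinitely many $w$, the cohomology of weight $w$ relative to the linear fields has dimension at least $\exp(\kappa w^{n/(n+1)})$* (Theorem VI.4).

The proof of (A) starts from an idea of Etingof and Schedler [ES10], who use holonomic $D$-modules to show that certain spaces of coinvariants of Hamiltonian vector fields are finite-dimensional. That is a statement about $H_0$. We reach all degrees by an induction with two halves. Finiteness of the homology below degree $q$ makes certain $D$-modules finitely generated, and locally nilpotent vector fields then force them to be holonomic. The Weil algebra converts this into finiteness in degree $q$. The passage from (A) to (B) uses the diagonal filtration of [GF69], written in terms of modules over differential operators (cf. [HK23]), and applies it to Rogers' $L_\infty$-algebra [Ro12]. For (C) we apply Laplace's method to Perchik's generating function.

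The paper is organized as follows. Sections I and II contain the proof of (A). In Section III we replace vector fields by their potentials, which can be localized. Section IV treats trivial coefficients on compact manifolds, and Section V treats tensor coefficients and abelian extensions of the corresponding groups. Section VI contains the proof of (C).

## 0. Preliminaries and notation

Throughout, $n\ge2$ and $M$ is a compact connected $n$-manifold without boundary. We treat two cases simultaneously:

* **(S)** $\omega$ is a volume form, and $r:=n-1$;
* **(H)** $\omega$ is a symplectic form, and $r:=1$.

In both cases $\xi\mapsto i_\xi\omega$ is a bijection from vector fields to $r$-forms. Each point has a *standard chart*, in which $\omega$ is the standard constant form on $\mathbb R^n$. We put
$$\mathfrak g:=\mathcal V(M,\omega)=\{\xi: i_\xi\omega\text{ is closed}\},\qquad \mathfrak g_{\rm ex}:=\{\xi: i_\xi\omega\text{ is exact}\}.$$
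Then $\mathfrak g_{\rm ex}$ is a closed ideal of finite codimension in $\mathfrak g$.

Let $\mathfrak p=\bigoplus_{w\ge-1}\mathfrak p_w$ be the Lie algebra of polynomial vector fields on $\mathbb R^n$ preserving the standard form. The fields of *weight* $w$ are those whose coefficients are homogeneous of degree $w+1$. Thus $\mathfrak p_0$ is the special linear or the symplectic Lie algebra. We give $\widehat{\mathfrak p}:=\prod_w\mathfrak p_w$ the product topology. The subalgebras $\mathfrak p_{\ge d}$ and $\widehat{\mathfrak p}_{\ge d}$ are defined in the obvious way. A continuous multilinear form on $\widehat{\mathfrak p}$ depends on only finitely many components.

We write $C_c(\mathfrak h,\mathfrak a)$ for the complex of continuous Lie algebra cochains ([Ne04, Def. B.1]), and omit $\mathfrak a$ if it is the trivial module $\mathbb R$. A complex is *of finite type* if its cohomology is finite-dimensional in each degree. If two complexes in a short exact sequence are of finite type, then so is the third.

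**Lemma 0.1.** *Let $\mathfrak h'\subseteq\mathfrak h$ be a closed subalgebra of finite codimension which acts nilpotently on $\mathfrak h/\mathfrak h'$, and let $\mathfrak a$ be a topological $\mathfrak h$-module. If $C_c(\mathfrak h',\mathfrak a)$ is of finite type, then so is $C_c(\mathfrak h,\mathfrak a)$.*

**Proof.** The Hochschild–Serre spectral sequence [HS53] has
$$E_1^{a,b}=H^b_c(\mathfrak h',\Lambda^a(\mathfrak h/\mathfrak h')^*\otimes\mathfrak a).$$
The coefficient module has a finite, topologically split filtration with quotients $\mathfrak a$. ∎

## I. Shears and holonomic modules

In this section, and in Section II up to Proposition II.2, all spaces are complexified. We put $V:=\mathbb C^n$, fix $d\ge1$, and write $L:=\mathfrak p_{\ge d}$. The $L$-module of polynomial $a$-forms on $V$ is denoted $\Omega^a$.

**Definition I.1.** A *shear* is a vector field $\xi=\ell^kv$ with $k\ge d+1$, where $\ell\in V^*$ and $v\in V$ are non-zero and $\ell(v)=0$. In case (H) we also require $i_v\omega=\ell$. Shears belong to $L$.

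Let $X:=V^j$. A vector field $\xi$ on $V$ induces a diagonal vector field $\xi_X$ on $X$, whose symbol is the function
$$\sigma_\xi(x,p)=\sum_{a=1}^jp_a(\xi(x_a))$$
on $T^*X$.

**Lemma I.2.** *The common zero set $\Sigma\subseteq T^*X$ of the symbols of all shears has dimension at most $\dim X$.*

**Proof.** Let $y_1,\dots,y_m\in V$ be distinct and non-zero. The forms $\ell$ with distinct non-zero values on these points form a dense open subset of $V^*$. For such an $\ell$ and each $a$, some polynomial $f$ divisible by $s^{d+1}$ satisfies $f(\ell(y_b))=\delta_{ab}$. If $v$ is admissible for $\ell$, then $f(\ell)v$ is a linear combination of shears, with value $v$ in $y_a$ and $0$ in the other points. In both cases (S) and (H), the vectors $v$ obtained in this way span $V$.

Put $x_0:=0$ and decompose $X$ into finitely many smooth strata, according to which of the equations $x_a=x_b$, $0\le a<b\le j$, hold. We have shown that the fields $\xi_X$ of the shears span the tangent spaces of each stratum. Hence $\Sigma$ lies in the union of the conormal bundles of the strata. ∎

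**Definition I.3.** A *form module* is an $L$-module
$$N=\Omega^{a_1}\otimes\cdots\otimes\Omega^{a_j}=\mathcal O(X)\otimes W,\qquad j\ge0,$$
where $\mathcal O(X)$ is the polynomial ring and $W$ is finite-dimensional. Let $D$ be the Weyl algebra of polynomial differential operators on $X$, and put $R:=D\otimes\operatorname{End}(W)$. This is a Noetherian ring, filtered by the order of operators, and $N$ is a left $R$-module.

The Lie derivative defines a homomorphism $\rho:L\to R$ for which $\rho(\xi)-\xi_X\otimes1$ has order zero. We let $L$ act on $R$ by left multiplication through $\rho$. The homology spaces $H_b(L,R)$ are then right $R$-modules.

**Lemma I.4.** *For each shear $\xi$, right multiplication by $\rho(\xi)$ is locally nilpotent on $H_b(L,R)$.*

**Proof.** Choose linear coordinates on $V$ with $\xi=z_1^k\partial_2$. Give $z_2$ the degree $k+1$ and all other coordinates the degree $1$. This grades the polynomial vector fields, the module $N$ and the ring $R$. Both $\xi$ and $\rho(\xi)$ have degree $-1$.

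The degrees of polynomial vector fields are bounded below, so $\operatorname{ad}\xi$ is locally nilpotent on $L$. The degrees of the elements of $R$ of a given order are also bounded below. Since $\rho(\xi)$ has a scalar symbol of order one, $\operatorname{ad}\rho(\xi)$ does not raise the order. It is therefore locally nilpotent on $R$. Hence
$$\delta:=\operatorname{ad}\xi\otimes1+1\otimes\operatorname{ad}\rho(\xi)$$
is locally nilpotent on the standard complex $\Lambda^\bullet L\otimes R$.

The sum of $\delta$ and right multiplication by $\rho(\xi)$ is the usual action of $\xi$ on this complex, which is null-homotopic by Cartan's formula. On homology, right multiplication by $\rho(\xi)$ thus equals $-\delta$. ∎

Recall that a finitely generated right $D$-module $Y$ is *holonomic* if its characteristic variety has dimension at most $\dim X$. The characteristic variety is the support in $T^*X$ of the graded module of a good filtration. We use Bernstein's theorem that $\operatorname{Tor}^D_a(Y,\mathcal O(X))$ is then finite-dimensional for all $a$. This is the preservation of holonomicity under the direct image to a point ([HTT08, Th. 3.2.3]).

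**Proposition I.5.** *If $Y:=H_b(L,R)$ is a finitely generated $R$-module, then $\operatorname{Tor}^R_a(Y,N)$ is finite-dimensional for every $a$.*

**Proof.** The module $Y$ is a finite sum of cyclic submodules $R/I$. By Lemma I.4, the right ideal $I$ contains a power of $\rho(\xi)$ for each shear $\xi$. Hence $\operatorname{gr}I$ contains a power of the central element $\sigma_\xi$ of
$$\operatorname{gr}R=\mathcal O(T^*X)\otimes\operatorname{End}(W).$$
The order filtration of $R/I$ is a good filtration over $D$, so the characteristic variety of $R/I$ lies in $\Sigma$. By Lemma I.2, $Y$ is a holonomic $D$-module.

For an idempotent $e\in\operatorname{End}(W)$ of rank one, the direct summand $Ye$ is holonomic as well. Morita equivalence gives $\operatorname{Tor}^R_a(Y,N)\cong\operatorname{Tor}^D_a(Ye,\mathcal O(X))$, and Bernstein's theorem applies. ∎

## II. Finiteness for formal vector fields

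The following lemma lowers the homological degree at the price of larger coefficients.

**Lemma II.1.** *For $q\ge1$ we have*
$$\dim H_q(L)\le\sum_{1\le j\le(q+1)/2}\dim H_{q+1-2j}(L,L^{\otimes j}).$$

**Proof.** Let $L^\vee$ be the graded dual of $L$. Consider the Weil algebra $\Lambda L^\vee\otimes SL^\vee$, whose symmetric generators have degree two. It is the free commutative differential graded algebra on $L^\vee$, hence acyclic in positive degrees. Since $d\ge 1$, it is finite-dimensional in each weight.

Filter it by the symmetric degree $j$. The first term of the spectral sequence consists of the spaces $H^i(L,S^jL^\vee)$, placed in total degree $i+2j$. No differential arrives in $H^q(L)$. This space must therefore be killed by the differentials leaving it, whose targets are subquotients of $H^{q+1-2j}(L,S^jL^\vee)$, $j\ge1$.

Now dualize in each weight and sum over the weights. It remains to note that $S^jL$ is a direct summand of $L^{\otimes j}$. ∎

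**Proposition II.2.** *All spaces $H_q(L)$ are finite-dimensional.*

**Proof.** The enveloping algebra $U$ of $L$ is graded and connected. The trivial right module therefore has a minimal free resolution $P$ with $P_i\cong H_i(L)\otimes U$. Let $q\ge1$, and assume by induction that $P_0,\dots,P_{q-1}$ are finitely generated.

(1) For a finite-dimensional subspace $H'\subseteq H_q(L)$, define a subcomplex $P'\subseteq P$ by
$$P'_i:=P_i\quad(i<q),\qquad P'_q:=H'\otimes U,\qquad P'_i:=0\quad(i>q).$$
It consists of finitely generated free modules. We call an $L$-module $N$ *good* if $H_i(P'\otimes_UN)$ is finite-dimensional for all $i<q$.

Let $N$ be a form module with associated ring $R$. As $R$ is Noetherian, the image of $P_q\otimes_UR$ in $P_{q-1}\otimes_UR$ is finitely generated. For all sufficiently large $H'$ we therefore have
$$H_b(P'\otimes_UR)=H_b(L,R)\qquad\text{for } b<q,$$
and these modules are finitely generated. Proposition I.5 and the spectral sequence
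$$\operatorname{Tor}^R_a(H_b(P'\otimes_UR),N)\Longrightarrow H_{a+b}(P'\otimes_UN)$$
show that $N$ is good. We fix $H'$ so that the finitely many form modules with at most $q$ factors are all good.

(2) The polynomial Poincaré Lemma gives an exact sequence of $L$-modules
$$0\to\mathbb C\to\Omega^0\to\cdots\to\Omega^{r-1}\to\mathfrak p\to0,$$
where $\mathfrak p$ is identified with the closed $r$-forms. Taking tensor powers, we obtain for $a\le q$ a finite left resolution of $\mathfrak p^{\otimes a}$ by good modules. Since $P'\otimes_U-$ is exact, $\mathfrak p^{\otimes a}$ is good.

The finite-dimensional module $Q:=\mathfrak p/L$ has a filtration with trivial quotients. Hence $\mathfrak p^{\otimes a}\otimes Q^{\otimes s}$ is good for $a\le q$ and every $s$.

(3) Let $1\le j\le(q+1)/2$ and $i:=q+1-2j$. The $j$-th tensor power of the complex $\mathfrak p\to Q$ yields an exact sequence
$$0\to L^{\otimes j}\to E^0\to\cdots\to E^j\to0,$$
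in which $E^s$ is a finite sum of copies of $\mathfrak p^{\otimes(j-s)}\otimes Q^{\otimes s}$. It follows that
$$\dim H_i(P'\otimes_UL^{\otimes j})\le\sum_{s=0}^j\dim H_{i+s}(P'\otimes_UE^s).$$
For $s<j$ we have $i+s\le q-j<q$, so the summand is finite by (2). For $s=j$ the whole complex $P'\otimes_UE^j$ is finite-dimensional.

Since $i<q$, the space on the left maps onto $H_i(L,L^{\otimes j})$. Lemma II.1 now shows that $H_q(L)$ is finite-dimensional. ∎

We return to real coefficients.

**Theorem II.3.** *Let $\widehat{\mathfrak h}\subseteq\widehat{\mathfrak p}$ be a closed subalgebra of finite codimension and $F$ a finite-dimensional continuous $\widehat{\mathfrak h}$-module. Then $H^q_c(\widehat{\mathfrak h},F)$ is finite-dimensional for every $q$.*

**Proof.** For large $d\ge1$, the subalgebra $\widehat{\mathfrak p}_{\ge d}$ lies in $\widehat{\mathfrak h}$ and annihilates $F$. It acts nilpotently on $\widehat{\mathfrak p}/\widehat{\mathfrak p}_{\ge d}$ because it raises weights. The complex $C_c(\widehat{\mathfrak p}_{\ge d})$ is the graded dual of $\Lambda^\bullet\mathfrak p_{\ge d}$, so it is of finite type by Proposition II.2. Lemma 0.1 completes the proof. ∎

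**Remark II.4.** The proof also applies to $W_n$ for $n\ge2$. One uses the shears of case (S) and replaces the form modules by the tensor powers of the module of all polynomial vector fields. This gives another proof of the finiteness theorem of [FKK22] in these dimensions.

**Problem II.** Find an explicit bound, in terms of $n$ and $q$, for the weights occurring in $H^q_c(\widehat{\mathfrak p})$. Our proof gives none.

## III. A local model for exact vector fields

A divergence free or Hamiltonian vector field cannot be multiplied by a cut-off function, but its potential can. In case (S) with $n\ge3$, the potentials form a Lie algebra only up to homotopy.

**Definition III.1.** Let $\mathcal L$ be the graded space with
$$\mathcal L^{-i}:=\Omega^{r-1-i}(M),\qquad0\le i\le r-1.$$
For $\alpha\in\mathcal L^0$, define $\xi_\alpha\in\mathfrak g_{\rm ex}$ by $d\alpha=-i_{\xi_\alpha}\omega$. Let $l_1$ be the de Rham differential in negative degrees and zero on $\mathcal L^0$. For $k\ge2$, put
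$$l_k(\alpha_1,\dots,\alpha_k):=\pm\, i_{\xi_{\alpha_k}}\cdots i_{\xi_{\alpha_1}}\omega$$
if all arguments have degree $0$, and $l_k:=0$ otherwise.

Rogers proved that, with suitable signs depending on $k$, this is an $L_\infty$-algebra, and that $\xi_{l_2(\alpha,\beta)}=[\xi_\alpha,\xi_\beta]$ [Ro12]. Thus $\alpha\mapsto\xi_\alpha$ defines a strict surjective morphism $\pi:\mathcal L\to\mathfrak g_{\rm ex}$. In case (H), $\mathcal L$ is the Poisson algebra. The same formulas for formal differential forms define $\pi:\widehat{\mathcal L}\to\widehat{\mathfrak p}$.

Let $\mathfrak h$ be a closed subalgebra of finite codimension in $\mathfrak g_{\rm ex}$ or in $\widehat{\mathfrak p}$, and let $F$ be a finite-dimensional continuous $\mathfrak h$-module. Put $\mathcal H:=\pi^{-1}(\mathfrak h)$. We write $C_c(\mathcal H,F)$ for the Chevalley–Eilenberg complex of continuous graded alternating maps $\mathcal H^a\to F$, $a\ge0$. An argument of degree $-i$ contributes $i+1$ to the degree of a cochain. In particular, *a cochain of degree $q$ has at most $q$ arguments*.

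**Lemma III.2.** *The complex $C_c(\mathcal H,F)$ is of finite type if and only if $C_c(\mathfrak h,F)$ is.*

**Proof.** The kernel of $\pi$ is the truncated de Rham complex
$$\mathcal Z=(\Omega^0\to\cdots\to\Omega^{r-2}\to\Omega^{r-1}_{\rm closed}).$$
For $k\ge2$, the bracket $l_k$ vanishes as soon as one argument lies in $\mathcal Z$. By Hodge theory, or by the formal Poincaré Lemma, we have $\mathcal H\cong\mathfrak h\oplus\mathcal Z$ as graded topological vector spaces. Moreover, $\mathcal Z$ is the direct sum of its finite-dimensional cohomology and a continuously contractible complex.

Filter the cochains by the number $p$ of arguments from $\mathfrak h$. The part of the differential coming from $l_1$ preserves $p$. The differential of $C_c(\mathfrak h,F)$ raises $p$ by one. For $k\ge2$, the $\mathcal Z$-component of $l_k$ raises $p$ by $k$. We obtain a first quadrant spectral sequence
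$$E_2^{p,s}=H^p_c(\mathfrak h,F)\otimes S^s\Longrightarrow H^{p+s}_c(\mathcal H,F).$$
Here $S$ is the algebra of graded alternating forms on $H(\mathcal Z)$. Each $S^s$ is finite-dimensional, and $S^0=\mathbb R$. This proves the "if" part.

For the converse we use induction on $p$. No differential leaves $E^{p,0}$, and the finitely many differentials arriving there start in columns $p'<p$. These columns consist of finite-dimensional spaces by induction. Hence $E_2^{p,0}$ is finite-dimensional if $E_\infty^{p,0}$ is. ∎

## IV. Finiteness on compact manifolds

Fix $x_0\in M$ and a standard chart centered there. Taylor expansion gives surjective morphisms $\mathfrak g_{\rm ex}\to\widehat{\mathfrak p}$ and $\mathcal L\to\widehat{\mathcal L}$. Let $\widehat{\mathfrak h}$ and $F$ be as in Theorem II.3. We denote the inverse images of $\widehat{\mathfrak h}$ in $\mathfrak g_{\rm ex}$, $\mathcal L$ and $\widehat{\mathcal L}$ by $\mathfrak h$, $\mathcal H$ and $\widehat{\mathcal H}$. By Theorem II.3 and Lemma III.2,
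$$C_c(\widehat{\mathcal L})\ \text{ and }\ C_c(\widehat{\mathcal H},F)\ \text{ are of finite type.}\tag{4.1}$$

### Local cochains

**Definition IV.1.** Let $A_k:=C^\infty(M^k)$, and let $D_k$ be the algebra of smooth differential operators on $M^k$. Let $\mathcal C$ be the space of graded alternating multidifferential operators $\mathcal L^a\to C^\infty(M)$, summed over $a\ge1$. Inserting the brackets $l_i$ as in the Chevalley–Eilenberg differential makes $\mathcal C$ a complex of left $D_1$-modules. Its external tensor power
$$\mathcal C_k:=A_k\otimes_{A_1^{\otimes k}}\mathcal C^{\otimes k}$$
is a complex of left $D_k$-modules. It has the following two properties.

(a) In a standard chart the $l_i$ have constant coefficients. Locally on $M^k$, the complex $\mathcal C_k$ is therefore the tensor product of the smooth functions with the fixed complex $C_c^{>0}(\widehat{\mathcal L})^{\otimes k}$. By (4.1), each $H^q(\mathcal C_k)$ is the module of sections of a vector bundle $\mathbf H^q$ of finite rank. The $D_k$-module structure is a flat connection on this bundle.

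(b) By the Leibniz rule, the module of all $a$-linear differential operators is $D_1\otimes_{A_1}\mathcal W$, where $\mathcal W$ consists of the operators of order zero in the first argument. The module $\mathcal W$ is a direct sum of modules of sections of vector bundles, and the alternating operators form a direct summand of $D_1\otimes_{A_1}\mathcal W$. Hence the terms of $\mathcal C_k$ are projective $D_k$-modules.

For a closed set $Z\subseteq M^k$, let $\mathcal D'_Z$ be the right $D_k$-module of continuous functionals on $A_k$ supported in $Z$. We define the complex
$$B_k(Z):=\mathcal D'_Z\otimes_{D_k}\mathcal C_k.$$
A *diagonal* in $M^k$ is a submanifold defined by a possibly empty set of equations $x_a=x_b$, $0\le a<b\le k$. Let $\Delta_k$ be the union of all diagonals other than $M^k$, and put
$$\overline B_k:=B_k(M^k)/B_k(\Delta_k).$$
For $k=0$ this is $\mathbb R$.

If $Z$ and $Z'$ are unions of diagonals, then the sequence
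$$0\to\mathcal D'_{Z\cap Z'}\to\mathcal D'_Z\oplus\mathcal D'_{Z'}\to\mathcal D'_{Z\cup Z'}\to0\tag{4.2}$$
is exact. Indeed, $Z$ and $Z'$ are locally finite unions of linear subspaces in suitable charts. They are thus regularly situated, and (4.2) is Łojasiewicz's decomposition theorem for such sets ([Ma66, Ch. VII, §1]). We also use Schwartz's theorem that a distribution supported on a submanifold is locally a unique finite sum of transversal derivatives of distributions on that submanifold.

**Lemma IV.2.** *If $Z$ is a union of diagonals, then $B_k(Z)$ is of finite type. In particular, $\overline B_k$ is of finite type.*

**Proof.** Intersections of diagonals are diagonals. By (4.2), property (b) and induction on the number of diagonals, we may assume that $Z$ is a single diagonal.

Let $\mathcal K^p_Z$ be the space of currents of degree $p$ supported in $Z$, so that $\mathcal K_Z^{nk}=\mathcal D'_Z$. For a left $D_k$-module $Y$, consider the de Rham complex $\mathcal K^\bullet_Z\otimes_{A_k}Y$. If $Y$ is projective, its only cohomology is $\mathcal D'_Z\otimes_{D_k}Y$, in degree $nk$. It suffices to check this for $Y=D_k$, where the order filtration reduces it to the exactness of the Koszul complex. Up to a shift by $nk$, the complex $B_k(Z)$ therefore has the cohomology of the double complex
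$$\mathcal K_Z^p\otimes_{A_k}\mathcal C_k^q,\qquad0\le p\le nk,\quad q\ge0.$$

By (a), the cohomology in the $q$-direction consists of the currents supported in $Z$ with values in $\mathbf H^q$. Let $e$ be the codimension of $Z$. By Schwartz's theorem, the complex of currents supported in $Z$ is locally the tensor product of the complex of currents on $Z$ with a Koszul complex in the transversal derivatives. This Koszul complex has one-dimensional cohomology, in degree $e$. The second term of the spectral sequence is thus $H^{p-e}(Z,\mathbf H^q)$, the cohomology of a compact manifold with coefficients in a local system of finite rank. These spaces are finite-dimensional. ∎

### The diagonal filtration

Multiplication of cochains turns $\gamma\in\mathcal C_k$ into a cochain $\widetilde\gamma$ on $\mathcal L$ with values in $A_k$. For $\gamma=f\otimes\gamma_1\otimes\cdots\otimes\gamma_k$, its value in $x\in M^k$ is $f(x)\,\gamma_1(x_1)\cdots\gamma_k(x_k)$. The assignment $\gamma\mapsto\widetilde\gamma$ is $D_k$-linear, and the differential is a derivation. We thus obtain chain maps
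$$\mu_k:C_c(\widehat{\mathcal H},F)\otimes B_k(M^k)\to C_c(\mathcal H,F),\qquad c\otimes u\otimes\gamma\mapsto c\cdot(u\circ\widetilde\gamma).$$
They are invariant under the symmetric group $S_k$, acting with the Koszul signs. Put $\mathcal F_k:=\sum_{i\le k}\operatorname{im}\mu_i$.

**Lemma IV.3.** *The subcomplex $\mathcal F_q$ contains all cochains of degree $q$, and $\mu_k$ induces an isomorphism of complexes*
$$C_c(\widehat{\mathcal H},F)\otimes\overline B_k^{\,S_k}\longrightarrow\mathcal F_k/\mathcal F_{k-1}.\tag{4.3}$$

**Proof.** Since $\mu_k$ is a chain map, only the underlying graded spaces matter, and we may take $F=\mathbb R$. In steps (1)–(3) we assume that $\mathcal H=\mathcal L$.

(1) By the kernel theorem, a cochain with $k$ arguments is a distributional section over $M^k$. It lies in the image of $\mu_k$, with all $\gamma_i$ linear and of order zero. This proves the first assertion.

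(2) We show that $\mu_k$ maps $C_c(\widehat{\mathcal L})\otimes B_k(\Delta_k)$ into $\mathcal F_{k-1}$. By (4.2), it suffices to consider $u\otimes\gamma$ with $u$ supported on a single diagonal $\{x_a=x_b\}\cong M^{k-1}$. Moving the transversal derivatives from $u$ to $\gamma$, we may assume that $u$ is a distribution on this diagonal.

If $a\ge1$, then on the diagonal the $a$-th and $b$-th factors of $\gamma$ multiply to a single local cochain. If $a=0$, the $b$-th factor becomes an element of $C_c(\widehat{\mathcal L})$. In both cases the result lies in $\operatorname{im}\mu_{k-1}$. Hence (4.3) is well defined, and averaging over $S_k$ shows that it is surjective.

(3) Suppose that $\mu_k(\sum_\nu c_\nu\otimes b_\nu)\in\mathcal F_{k-1}$, where the $c_\nu$ are linearly independent and the $b_\nu$ are $S_k$-invariant. Choose pairwise disjoint chart domains $U_0,\dots,U_k$ with $x_0\in U_0$. We evaluate on tuples of sections, each with compact support in one of the $U_i$, such that each of $U_1,\dots,U_k$ occurs at least once.

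All elements of $\mathcal F_{k-1}$ vanish on such tuples, because $k-1$ points cannot meet $k$ disjoint sets. In $\mu_k$, only the sets $U_{\sigma(1)}\times\cdots\times U_{\sigma(k)}$, $\sigma\in S_k$, contribute, and by symmetry they contribute equally. On $U_1\times\cdots\times U_k$, the sections supported in $U_i$ must be inserted into the $i$-th factor, and those supported in $U_0$ into $c_\nu$. The $c_\nu$ remain independent on sections supported in $U_0$. Hence each $b_\nu$ vanishes whenever its $i$-th factor is evaluated on sections supported in $U_i$, for all $i$.

By (b), we may write $b_\nu$ with distributional coefficients in such a way that the first argument of each factor is not differentiated. Products of these $k$ arguments span a dense space of test sections on $U_1\times\cdots\times U_k$. Inserting cut-off monomials into the other arguments shows, by induction on their degree, that all coefficients vanish on this set. Such sets cover $M^k\setminus\Delta_k$. Therefore $b_\nu\in B_k(\Delta_k)$, and (4.3) is injective.

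(4) In general, $\widehat{\mathcal H}$ and $\mathcal H$ are the common kernels of linearly independent elements $\lambda_1,\dots,\lambda_m\in C^1_c(\widehat{\mathcal L})$. Their cochain algebras are the quotients of $C_c(\widehat{\mathcal L})$ and $C_c(\mathcal L)$ by the ideals generated by the $\lambda_i$.

The algebra $C_c(\widehat{\mathcal L})$ is free over the exterior algebra $\Lambda(\lambda_1,\dots,\lambda_m)$. By the case already proved, so are the quotients $\mathcal F_k/\mathcal F_{k-1}$ for $\mathcal L$. The filtration therefore splits over this exterior algebra. Reduction modulo the $\lambda_i$ gives both assertions for $\mathcal H$. ∎

**Theorem IV.4.** *All spaces $H^q_c(\mathfrak h,F)$ are finite-dimensional. In particular, this holds for $H^q_c(\mathfrak g_{\rm ex},\mathbb R)$ and $H^q_c(\mathcal V(M,\omega),\mathbb R)$.*

**Proof.** By (4.1), Lemma IV.2 and the Künneth formula, the left-hand side of (4.3) is of finite type. Hence each $\mathcal F_k$ is of finite type. By Lemma IV.3, $H^q(\mathcal F_q)$ maps onto $H^q_c(\mathcal H,F)$, so the first assertion follows from Lemma III.2.

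For the second, take $\widehat{\mathfrak h}=\widehat{\mathfrak p}$ and apply Lemma 0.1 to $\mathfrak g_{\rm ex}\subseteq\mathfrak g$. ∎

## V. Tensor coefficients and abelian extensions

Let $T\to M$ be a tensor bundle. For each open set $U\subseteq M$, the Lie derivative makes $\Gamma(U,T)$ a topological $\mathfrak g$-module. Let $\mathfrak h\subseteq\mathfrak g_{\rm ex}$ be the subalgebra of fields vanishing in $x_0$. It acts on the fiber $F:=T_{x_0}$, and Theorem IV.4 applies with $\widehat{\mathfrak h}=\widehat{\mathfrak p}_{\ge0}$. The next lemma is a version of Shapiro's Lemma.

**Lemma V.1.** *Let $U\subseteq M$ be open and diffeomorphic to $\mathbb R^n$. Suppose that there is a smooth family $(\varphi_x)_{x\in U}$ of $\omega$-preserving diffeomorphisms with $\varphi_x(x_0)=x$, for which all fields*
$$Y_v(x):=(\partial_v\varphi_x)\circ\varphi_x^{-1},\qquad v\in\mathbb R^n,$$
*lie in $\mathfrak g_{\rm ex}$. Then $H^q_c(\mathfrak g_{\rm ex},\Gamma(U,T))\cong H^q_c(\mathfrak h,F)$.*

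**Proof.** The complex $C_c(\mathfrak g_{\rm ex},\Gamma(U,T))$ is the complex of $T$-valued forms of the action Lie algebroid $U\times\mathfrak g_{\rm ex}$. This means that its differential can be evaluated by the Koszul formula on arbitrary smooth maps $\sigma:U\to\mathfrak g_{\rm ex}$. One uses the vector field $\underline\sigma(x):=\sigma(x)(x)$ on $U$, and the bracket and action
$$[\![\sigma,\tau]\!]:=[\sigma,\tau]+\partial_{\underline\sigma}\tau-\partial_{\underline\tau}\sigma,\qquad(\nabla_\sigma s)(x):=(\sigma(x).s)(x).$$

For $\eta\in\mathfrak h$, put $\widetilde\eta(x):=(\varphi_x)_*\eta$. Then $\underline{Y_v}=v$ and $\underline{\widetilde\eta}=0$. Hence $(v,\eta)\mapsto Y_v(x)+\widetilde\eta(x)$ is a smooth family of isomorphisms $\mathbb R^n\oplus\mathfrak h\to\mathfrak g_{\rm ex}$, whose inverses also form a smooth family. The Maurer–Cartan equation and the relation $\partial_v\widetilde\eta=-[Y_v,\widetilde\eta]$ give
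$$[\![Y_v,Y_{v'}]\!]=0,\qquad[\![Y_v,\widetilde\eta]\!]=0,\qquad[\![\widetilde\eta,\widetilde{\eta'}]\!]=\widetilde{[\eta,\eta']}.$$

Trivialize $T|_U\cong U\times F$ by means of the $\varphi_x$. Then $\nabla_{Y_v}=\partial_v$, and $\nabla_{\widetilde\eta}$ is the action of $\eta$ on $F$. Our complex is thus the total complex of $C_c^b(\mathfrak h,\Omega^a(U)\otimes F)$, where $\mathfrak h$ acts only on $F$. The continuous homotopy operator of the Poincaré Lemma on $U$ completes the proof. ∎

**Theorem V.2.** *For every tensor bundle $T$ and every $q$, the spaces $H^q_c(\mathfrak g_{\rm ex},\Gamma(M,T))$ and $H^q_c(\mathcal V(M,\omega),\Gamma(M,T))$ are finite-dimensional.*

**Proof.** Given $x_0$, choose $\xi_1,\dots,\xi_n\in\mathfrak g_{\rm ex}$ whose values form a basis of the tangent space in $x_0$. The products $\exp(t_1\xi_1)\cdots\exp(t_n\xi_n)$ provide a family as in Lemma V.1 on a neighborhood of $x_0$.

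Choose a finite open cover of $M$ subordinate to such neighborhoods, all of whose non-empty intersections $U$ are diffeomorphic to $\mathbb R^n$. By Lemma V.1 and Theorem IV.4, each complex $C_c(\mathfrak g_{\rm ex},\Gamma(U,T))$ is of finite type. Partitions of unity give exact Mayer–Vietoris sequences for these complexes. Induction on the number of open sets now proves the assertion for $\mathfrak g_{\rm ex}$, and Lemma 0.1 proves it for $\mathfrak g$. ∎

**Corollary V.3.** *Let $G$ be the simply connected covering group of $\operatorname{Diff}(M,\omega)_0^{\rm op}$, and let $\mathfrak a$ be $\mathbb R$ or $\Gamma(M,T)$. In each degree, the derivation map $H^q_s(G,\mathfrak a)\to H^q_c(\mathfrak g,\mathfrak a)$ has finite-dimensional image and cokernel. The equivalence classes of Lie group extensions of $G$ by the module $\mathfrak a$ form a finite-dimensional vector space.*

**Proof.** The first assertion follows from Theorems IV.4 and V.2. The extensions are classified by $H^2_s(G,\mathfrak a)$, and in this degree the derivation map is injective for simply connected groups ([Ne04, Prop. II.6, Cor. VII.3]). ∎

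## VI. The total cohomology is infinite-dimensional

The complex $C_c(\widehat{\mathfrak p})$ is the direct sum of its finite-dimensional parts of weight $w$. Let $\chi_w$ be the Euler characteristic of the weight $w$ part of the relative cohomology $H^*_c(\widehat{\mathfrak p},\mathfrak p_0;\mathbb R)$.

Let $K\subseteq{\rm SU}(n)$ be the special unitary group in case (S) and the compact symplectic group in case (H). Its Lie algebra $\mathfrak k$ is a compact form of $\mathfrak p_0\otimes\mathbb C$. We write $|u|$ for the Hilbert–Schmidt norm on $\mathfrak k_{\mathbb C}$. The relative cochains are the invariant alternating forms on $\mathfrak p/\mathfrak p_0$. As in [Pe76], we therefore have for $0<|t|<1$
$$\chi(t):=\sum_w\chi_wt^w=\int_K\det(1-t^{-1}k)\,\Pi(t,k)\,dk,\qquad\Pi(t,k):=\prod_{w\ge1}\det(1-t^wk\,|\,\mathfrak p_w).\tag{6.1}$$
Taking logarithms gives
$$\log\Pi(t,k)=-\sum_{m\ge1}\frac{f(t^m,k^m)}m,\qquad f(t,k):=\sum_{w\ge1}t^w\operatorname{tr}(k\,|\,\mathfrak p_w).\tag{6.2}$$

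In case (H) we have $\mathfrak p_w\cong S^{w+2}V^*$. In case (S), $\mathfrak p_w$ is the kernel of the surjection ${\rm div}:V\otimes S^{w+1}V^*\to S^wV^*$. Hence
$$f(t,k)=\frac{\nu(t,k)}{\det(1-tk^{-1})}+f_0(t,k),\qquad\nu(t,k):=\begin{cases}t^{-1}\operatorname{tr}k-1&\text{in case (S)},\\ t^{-2}&\text{in case (H)},\end{cases}\tag{6.3}$$
where $f_0$ is a polynomial in $t^{-1}$ and the entries of $k^{\pm1}$. In both cases $\nu(1,1)=r$.

From now on we put
$$\alpha:=\frac{\pi}{n+1},\qquad z:=e^{i\alpha},\qquad\gamma:=r\,\zeta(n+1),\qquad t:=e^{-sz},$$
and let $s>0$ tend to zero. This ray is chosen because of the following inequality.

**Lemma VI.1.** *The function $G(u):=-\operatorname{Re}\det(z+u)^{-1}$ on $\mathfrak k$ vanishes at infinity. It satisfies $G(u)\le\cos\alpha$, with equality only for $u=0$.*

**Proof.** The eigenvalues of $z+u$ have real part $\cos\alpha$. Write them as $e^{i\beta_j}\cos\alpha/\cos\beta_j$ with $|\beta_j|<\pi/2$. Then
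$$G(u)=-(\cos\alpha)^{-n}\cos(\beta_1+\dots+\beta_n)\prod_{j=1}^n\cos\beta_j,$$
which tends to zero for $|u|\to\infty$.

If $G(u)>0$, choose $\beta_0\in(-\pi/2,\pi/2)$ with $\sum_{j=0}^n\beta_j\equiv\pi\pmod{2\pi}$. Then $\sum_{j=0}^n|\beta_j|\ge\pi$. Since $\log\cos$ is strictly concave and decreasing on $[0,\pi/2)$, we obtain
$$G(u)=(\cos\alpha)^{-n}\prod_{j=0}^n\cos\beta_j\le\cos\alpha.$$
Equality forces all $\beta_j$ to have modulus $\alpha$ and the same sign. Then $u$ is scalar, and $\operatorname{tr}u=0$ gives $u=0$. ∎

We have $\dim\mathfrak p_w\le Cw^{n-1}$ for $w\ge1$. The eigenvalues of $u\in\mathfrak k_{\mathbb C}$ on $\mathfrak p_w$ have modulus at most $(w+2)|u|\le3w|u|$. Put $\delta_0:=(\cos\alpha)/6$. If $k\in K$, or if $k=e^{su}$ with $u\in\mathfrak k_{\mathbb C}$ and $|u|\le\delta_0$, it follows that
$$s^n|f(t^m,k^m)|\le Cs^n\sum_{w\ge1}w^{n-1}e^{-msw(\cos\alpha)/2}\le C'm^{-n}.\tag{6.4}$$
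This bound permits termwise limits in $s^n\log\Pi$.

**Lemma VI.2.** *Let $K_s:=\{e^{su}:u\in\mathfrak k,\ |u|\le\delta\}$, and let $I(s)$ be the contribution of $K_s$ to the integral (6.1). If $\delta>0$ is sufficiently small, then $s^n\log|I(s)|\to\gamma\cos\alpha$.*

**Proof.** By (6.2)–(6.4), the holomorphic functions $\Phi_s(u):=s^n\log\Pi(t,e^{su})$ converge uniformly on the complex ball $|u|\le\delta_0$ to
$$\Phi(u)=-\gamma\det(z+u)^{-1}.$$
On smaller balls, all derivatives converge as well. For $u\in\mathfrak k$ we have $\operatorname{tr}u=0$ and $\operatorname{tr}u^2=-|u|^2$. Together with $z^{n+1}=-1$, this gives
$$\Phi(u)=\gamma z-\frac{\gamma}{2z}|u|^2+O(|u|^3).$$

Each $\Phi_s$ is invariant under $\operatorname{Ad}(K)$, and $\mathfrak k$ is compact and simple. Hence
$$\Phi_s(u)=\Phi_s(0)-b_s|u|^2+O(|u|^3)\qquad(u\in\mathfrak k),$$
with a remainder uniform in $s$, and with $\Phi_s(0)\to\gamma z$ and $b_s\to\gamma/2z$. The last limit has positive real part. For small $\delta$ and $s$, there is thus a fixed $b>0$ with
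$$\operatorname{Re}(\Phi_s(u)-\Phi_s(0))\le-b|u|^2\qquad\text{for }u\in\mathfrak k,\ |u|\le\delta.$$

We also have $\det(1-t^{-1}e^{su})=(-s)^n\det(z+u)(1+o(1))$, uniformly in $u$. Substitute $k=e^{su}$ and $u=s^{n/2}y$ in $I(s)$. Dominated convergence gives
$$I(s)=e^{s^{-n}\Phi_s(0)}\,s^{\,n+(1+n/2)\dim K}\Big(C''\int_{\mathfrak k}e^{-\gamma|y|^2/2z}\,dy+o(1)\Big)$$
with $C''\ne0$. The complex Gaussian integral does not vanish, and the assertion follows. ∎

**Lemma VI.3.** *For each $\delta>0$ we have*
$$\limsup_{s\to0}\ \sup_{k\in K\setminus K_s}s^n\log|\Pi(t,k)|<\gamma\cos\alpha.$$

**Proof.** Fix $m$, and consider a sequence $s\to0$ with elements $k_s\in K$. Write $k_s^m=e^{msu_s}$, where $u_s\in\mathfrak k$ has minimal norm. After passing to a subsequence, there are two possibilities.

If $u_s\to u$, then (6.3) gives
$$-s^n\operatorname{Re}f(t^m,k_s^m)\to r\,m^{-n}G(u).$$
If $|u_s|\to\infty$, then the same expression tends to zero. Indeed, all eigenvalues of $(1-t^mk_s^{-m})/s$ are bounded away from zero, and at least one of them tends to infinity.

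By Lemma VI.1, the limit is at most $r\,m^{-n}\cos\alpha$ in both cases. If $m=1$ and $k_s\notin K_s$, then $|u_s|>\delta$. The limit is then at most $r\cos\alpha-\eta$, where $\eta>0$ depends only on $\delta$. Summing over $m$ with the help of (6.4), we see that the limit superior in the lemma is at most $\gamma\cos\alpha-\eta$. ∎

**Theorem VI.4.** *In both cases (S) and (H), and in every dimension $n\ge2$,*
$$\limsup_{w\to\infty}\frac{\log|\chi_w|}{w^{n/(n+1)}}\ \ge\ (n+1)\cos\Big(\frac\pi{n+1}\Big)\Big(\frac{r\,\zeta(n+1)}{n^n}\Big)^{1/(n+1)}>0.$$
*The total cohomology $H^*_c(\widehat{\mathfrak p},\mathbb R)$ is infinite-dimensional, and $H^q_c(\widehat{\mathfrak p},\mathbb R)\ne0$ for infinitely many $q$.*

**Proof.** Lemmas VI.2 and VI.3 give
$$s^n\log|\chi(e^{-sz})|\to\gamma\cos\alpha.\tag{6.5}$$
Let $\kappa>0$ be larger than the limit superior in the theorem. Then $\sum_{w\ge1}|\chi_w|\exp(-\kappa w^{n/(n+1)})$ converges. Consequently
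$$\log|\chi(e^{-sz})|\le O(1)+\max_{w\ge0}\big(\kappa w^{n/(n+1)}-ws\cos\alpha\big)=O(1)+\frac{\kappa^{n+1}n^n}{(n+1)^{n+1}(s\cos\alpha)^n}.$$
Comparison with (6.5) proves the inequality.

In particular, the relative cohomology is non-zero in infinitely many weights. In each weight $w$, the Hochschild–Serre spectral sequence for the reductive subalgebra $\mathfrak p_0$ has
$$E_2^{a,b}=H^a_c(\widehat{\mathfrak p},\mathfrak p_0;\mathbb R)_w\otimes H^b(\mathfrak p_0).$$
The non-zero term $E_2^{a,0}$ with the smallest $a$ survives. Hence $H^*_c(\widehat{\mathfrak p},\mathbb R)$ is also non-zero in infinitely many weights. By Theorem II.3, only finitely many of these weights occur in any one degree. ∎

**Remark VI.5.** The exponent $n/(n+1)$ is optimal, also for the dimension of the cohomology. Indeed,
$$\prod_{w\ge1}(1+e^{-sw})^{\dim\mathfrak p_w}\le\exp(Cs^{-n}),$$
so the whole cochain complex of weight $w$ has dimension at most $\exp(O(w^{n/(n+1)}))$.

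**Problem VI.** The classes of Theorem VI.4 define characteristic classes of foliations with a transverse volume form or a transverse symplectic form. Are infinitely many of them non-zero on actual foliations? For the class of [GKF72], this question is discussed in [KoM09].
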